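\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defi}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title[Uniqueness of ground states for anisotropic dispersion]{Uniqueness and nondegeneracy of ground states\\ for nonlinear Schr\"odinger equations\\ with anisotropic dispersion of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ground state of $m(D)u=|u|^{q-2}u$ is unique and nondegenerate when $q$ is a subcritical even integer and the symbol $m$ is a positive constant plus a sum of powers of seminorms, one of which is a smooth norm with positively curved unit sphere. The operator may have any order. It need not be homogeneous, have a plane of symmetry, or obey a maximum principle.

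The proof rests on an inequality of Brunn--Minkowski type for sharp Sobolev constants. We derive it from the logarithmic Brunn--Minkowski inequality, applied to the Feynman integrals of a Gaussian field.

The same inequality shows that, in the mass-subcritical range, the mass of the ground state increases with the frequency. The results apply in particular to the Schr\"odinger equation with anisotropic fourth-order dispersion.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Ground states are the solitary waves of least action of a dispersive equation. Much of the theory of stability and blow-up requires that they be unique up to the symmetries of the equation, and that the kernel of the linearized operator be generated by these symmetries.

For the Laplacian, both facts are classical, see~\cite{Kw,We}. For the fractional Laplacian of order less than two, they are due to Frank and Lenzmann~\cite{FL} and to Frank, Lenzmann and Silvestre~\cite{FLS}. These proofs reduce the problem to radial functions, count sign changes, and use an identity produced by scaling.

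None of these steps is available for a general dispersion relation. A basic example is
\begin{equation}\label{aniso}
-\Delta u+\sum_{i=1}^k\beta_i\,\partial_i^4u+\omega u=|u|^{q-2}u\quad\mbox{in }\R^n,\qquad \beta_i,\ \omega>0,
\end{equation}
which describes the standing waves of the Schr\"odinger equation with anisotropic fourth-order dispersion studied by Fibich, Ilan and Schochet~\cite{FIS}. When $q$ is an even integer, Lenzmann and Sok~\cite{LS} and Bugiera, Lenzmann and Sok~\cite{BLS} obtained symmetry results for ground states of operators of arbitrary order by working in Fourier space. These results leave open whether the ground state of the nonlinear problem is unique. On the line, there are uniqueness and nondegeneracy results for special symbols, see~\cite{AT,Al}. We refer to~\cite{BCSN} for the isotropic equation with mixed dispersion.

Here we solve the uniqueness and nondegeneracy problem, at every frequency and for every subcritical even integer $q$, for a large class of symbols that includes the one in~\eqref{aniso}. We show that the sharp Sobolev constant satisfies a convexity inequality with respect to the symbol. Being an infimum of linear functions of the symbol, this constant is also concave. The two properties together leave room for only one optimizer.
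\medskip

Our setting is as follows. We fix $n\ge1$ and an \emph{even integer} $q\ge4$. We write $\hat u(\xi)=\int e^{-2\pi i x\cdot\xi}u(x)\,dx$, and $m(D)$ for the Fourier multiplier with symbol $m$. We consider
\begin{equation}\label{eq}
m(D)u=|u|^{q-2}u\quad\mbox{in }\R^n,
\end{equation}
with
\begin{equation}\label{symbol}
m(\xi)=\omega+\sum_{j=1}^J N_j(\xi)^{\alpha_j}.
\end{equation}
Here $\omega>0$, $\alpha_j>0$, and $N_1,\dots,N_J$ are nonzero seminorms on $\R^n$ whose sum is a norm. We always assume the subcriticality condition
\begin{equation}\label{sub}
1/m\in L^{q/(q-2)}(\R^n).
\end{equation}
For the uniqueness results we also require one of the following conditions:
\begin{itemize}
\item[(H1)] one of the $N_j$ is a \emph{regular norm}, that is, a norm of class $C^2$ away from the origin whose Hessian at each $\xi\neq0$ is positive definite on $\xi^\perp$;
\item[(H2)] if $N_j(\xi)=N_j(\eta)$ for all $j$, then $\eta=\pm\xi$.
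\end{itemize}

Given any even symbol $m$ with positive infimum that satisfies~\eqref{sub}, let $H_m$ be the space of functions $u\in L^2(\R^n;\mathbb C)$ for which
\[
\|u\|_m^2:=\int_{\R^n}m|\hat u|^2\,d\xi<\infty .
\]
With $q':=q/(q-1)$, the inequalities of Hausdorff--Young and H\"older give
\begin{equation}\label{HY}
\|u\|_q\le\|\hat u\|_{q'}\le\|1/m\|_{q/(q-2)}^{1/2}\,\|u\|_m .
\end{equation}
Hence the Sobolev constant
\[
S(m):=\inf_{u\in H_m\setminus\{0\}}R_m(u),\qquad\mbox{where }\ R_m(u):=\frac{\|u\|_m^2}{\|u\|_q^2},
\]
is positive.

\begin{defi}
An optimizer is a function $u\in H_m\setminus\{0\}$ with $R_m(u)=S(m)$. A ground state is an optimizer that solves~\eqref{eq} in the weak sense.
\end{defi}

Every optimizer is a positive multiple of a ground state, and every ground state satisfies
\begin{equation}\label{norm}
\|u\|_m^2=\|u\|_q^q=S(m)^{q/(q-2)}.
\end{equation}

Our first result compares the Sobolev constants of three symbols. For $\tau\in\R^J$ we set
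\[
K_\tau:=\{\xi\in\R^n:\ N_j(\xi)\le e^{\tau_j}\mbox{ for all }j\}.
\]
To a positive function $\varrho\in L^1(\R^J)$ we associate the even symbol $m_\varrho$ defined by
\[
\frac1{m_\varrho(\xi)}:=\int_{\R^J}\varrho(\tau)\,\one_{K_\tau}(\xi)\,d\tau .
\]

\begin{teo}\label{BM}
Let $\varrho_0,\varrho_1,\varrho\in L^1(\R^J)$ be positive functions whose symbols satisfy~\eqref{sub}. Suppose that
\begin{equation}\label{mid}
\varrho\Big(\frac{\tau+\tau'}2\Big)^2\ge\varrho_0(\tau)\,\varrho_1(\tau')\qquad\mbox{for all }\tau,\tau'\in\R^J.
\end{equation}
Then
\[
S(m_\varrho)^2\le S(m_{\varrho_0})\,S(m_{\varrho_1}).
\]
\end{teo}

The symbols~\eqref{symbol} have the form $m_\varrho$ for an explicit log-concave function $\varrho$. This leads to:

\begin{cor}\label{logconv}
Let $m$ be as in~\eqref{symbol} and~\eqref{sub}. Then $\log S(m)$ is a convex function of $\log\omega$.
\end{cor}

The geometric input in Theorem~\ref{BM} is the logarithmic Brunn--Minkowski inequality, stated below as Theorem~\ref{logBM}. It was conjectured by B\"or\"oczky, Lutwak, Yang and Zhang~\cite{BLYZ} and has been established only recently, see~\cite{LLS} and the references therein. All our results depend on it, and we need it in arbitrarily high dimension even when $n=1$.

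We use it through the log-concavity of volumes of intersections of dilated convex sets, a connection due to Saroglou~\cite{Sa}. That Feynman integrals of high order are governed by a Sobolev constant is an old principle of field theory, going back to Lipatov~\cite{Li}. We apply this principle to the tensor product of two operators, which allows us to compare three symbols graph by graph.
\medskip

We can now state the main result. The linearized operators are understood in the weak sense, on the real-valued functions of $H_m$.

\begin{teo}\label{main1}
Let $m$ be as in~\eqref{symbol} and~\eqref{sub}, and assume {\rm(H1)} or {\rm(H2)}. Then there is a real and even ground state $Q$, with $\hat Q>0$ almost everywhere, such that the ground states of~\eqref{eq} are exactly the functions
\[
e^{i\vartheta}Q(\cdot-a),\qquad \vartheta\in\R,\quad a\in\R^n.
\]
Moreover, the operators
\[
L_+:=m(D)-(q-1)Q^{q-2}\qquad\mbox{and}\qquad L_-:=m(D)-Q^{q-2}
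\]
satisfy
\[
\ker L_+={\rm span}\{\partial_1Q,\dots,\partial_nQ\}\qquad\mbox{and}\qquad\ker L_-={\rm span}\{Q\}.
\]
\end{teo}

We write $Q_\omega$ when the dependence on the frequency matters. If the exponents $\alpha_j$ differ, the functions $Q_\omega$ are not related by scaling, so their mass cannot be computed explicitly. Its monotonicity, which is the slope condition of stability theory, nevertheless follows from Corollary~\ref{logconv}.

\begin{teo}\label{main2}
In the setting of Theorem~\ref{main1}, suppose that $\alpha_j\ge n(q-2)/2$ for all $j$, with strict inequality for at least one $j$. Then $\omega\mapsto\|Q_\omega\|_2^2$ is strictly increasing on $(0,\infty)$. Furthermore, for each $\mu>0$, the energy
\[
\mathcal E(u):=\frac12\sum_{j=1}^J\int_{\R^n}N_j^{\alpha_j}|\hat u|^2\,d\xi-\frac1q\|u\|_q^q
\]
has at most one minimizer on $\{u\in H_m:\ \|u\|_2^2=\mu\}$, up to phase and translation.
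\end{teo}

Some examples illustrate the range and the limits of these statements:
\begin{itemize}
\item Equation~\eqref{aniso} satisfies (H1), and~\eqref{sub} holds exactly when
\[
\frac{2n-k}4<\frac q{q-2}.
\]
Thus Theorem~\ref{main1} covers all subcritical even integers $q$. For the cubic equation in the plane with $k\ge1$, Theorem~\ref{main2} applies as well.
\item Let $m-\omega$ be a polynomial whose homogeneous components are convex and of even degree. Suppose that one of them has positive definite Hessian away from the origin. Each component is then a power of a seminorm, and (H1) holds. Such an operator need not have any linear symmetry other than $x\mapsto-x$.
\item One may take $m=\omega+N^\alpha$, with $N$ any regular norm and $\alpha>n(q-2)/q$, and then add any further powers of seminorms.
\item Terms with a negative sign cannot be allowed in general. Lenzmann and Weth~\cite{LW} showed that the ground states of the cubic equation for $\Delta^2+2\Delta+1+\varepsilon$ in the plane are nonradial for small $\varepsilon>0$, so that uniqueness fails.
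\item The assumption that $q$ is an even integer is essential to our method. We make no claim about other exponents, or about solutions that are not ground states.
\end{itemize}
\medskip

Section~\ref{sec1} is devoted to Theorem~\ref{BM} and Corollary~\ref{logconv}. Theorem~\ref{main1} is proved in Section~\ref{sec2}, and Theorem~\ref{main2} in Section~\ref{sec3}.

\section{A Brunn--Minkowski inequality for Sobolev constants: proofs of Theorem~\ref{BM} and Corollary~\ref{logconv}}\label{sec1}

We first recall the result from convex geometry that we need. The support function of a convex body $K$ is denoted by $h_K$.

\begin{teo}[Logarithmic Brunn--Minkowski inequality]\label{logBM}
Let $d\ge1$, let $K,L\subset\R^d$ be origin-symmetric convex bodies, and let $\lambda\in(0,1)$. Then the body
\[
\big\{x\in\R^d:\ x\cdot y\le h_K(y)^{1-\lambda}h_L(y)^\lambda\mbox{ for all }y\in\R^d\big\}
\]
has volume at least $|K|^{1-\lambda}|L|^\lambda$.
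\end{teo}

This statement is contained in~\cite[Theorem 3.2]{LLS}: it is the limit of the inequality~(3.8) proved there for chord integrals, as their order tends to one. We use the following consequence, compare~\cite{Sa}.

\begin{lem}\label{vol}
Let $p_1,\dots,p_\ell$ be seminorms on $\R^d$ whose sum is a norm. For $s\in\R^\ell$, let $\mathcal K_s:=\{x:\ p_i(x)\le e^{s_i}\mbox{ for all }i\}$. Then $s\mapsto|\mathcal K_s|$ is log-concave.
\end{lem}

\begin{proof}
Write $p_i(x)=\sup_{y\in Y_i}x\cdot y$, with $Y_i\subset\R^d$. For $y\in Y_i$ we have $h_{\mathcal K_s}(y)\le e^{s_i}$. Hence the body that Theorem~\ref{logBM} associates with $\mathcal K_s$ and $\mathcal K_{s'}$ is contained in $\mathcal K_{(1-\lambda)s+\lambda s'}$.
\end{proof}

Next we relate Sobolev constants to Gaussian fields. Let $w\ge0$ be even, bounded and integrable on $\R^d$, let $\delta>0$, and set $\gamma(x):=e^{-\delta|x|^2}$. We define
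\[
T_w:=w^{1/2}(D),\qquad \sigma_\delta(w):=\|T_w\|_{L^2(\R^d)\to L^q(\gamma\,dx)},
\]
where both spaces consist of real-valued functions.

Given an integer $k\ge1$, take $k$ labelled vertices with $q$ labelled half-edges each. Let $\mathcal G_k$ be the set of pairings of the $qk$ half-edges. Each $\Gamma\in\mathcal G_k$ is a graph, possibly with loops and multiple edges, and we orient its edges arbitrarily. For a vector $\xi=(\xi_e)$ with one entry $\xi_e\in\R^d$ for each edge, let $\partial_v\xi$ be the sum of the $\xi_e$ entering the vertex $v$ minus the sum of those leaving it. The Feynman integral of $\Gamma$ is
\begin{equation}\label{Z}
Z_\Gamma(w):=\int\prod_e w(\xi_e)\prod_v\hat\gamma(\partial_v\xi)\,d\xi .
\end{equation}

\begin{lem}\label{wick}
We have
\[
\sigma_\delta(w)=\lim_{k\to\infty}\sqrt{\frac{e}{qk}}\,\Big(\sum_{\Gamma\in\mathcal G_k}Z_\Gamma(w)\Big)^{1/(qk)}.
\]
\end{lem}

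\begin{proof}
Let $\phi$ be a measurable, real, centered Gaussian field with covariance $\E\,\phi(x)\phi(y)=\hat w(x-y)$. Since $\hat w$ is bounded, $\phi$ is a Gaussian vector in $L^q(\gamma\,dx)$. We denote its norm in this space by $X$.

Since $q$ is even, Wick's formula gives
\[
\E X^{qk}=\sum_{\Gamma\in\mathcal G_k}\int\prod_e\hat w(x_{e^+}-x_{e^-})\prod_v\gamma(x_v)\,dx=\sum_{\Gamma\in\mathcal G_k}Z_\Gamma(w),
\]
where $e^\pm$ are the endpoints of $e$. The second equality follows by inserting the Fourier integral for each factor $\hat w$ and integrating in $x$.

For $g\in L^{q'}(\gamma\,dx)$, the variance of $\int\phi\, g\,\gamma\,dx$ is $\|T_w^*g\|_2^2$. Its supremum over the unit ball is therefore $\sigma^2$, with $\sigma:=\sigma_\delta(w)$. Comparing $X$ with these linear functionals, we get
\[
(\E X^r)^{1/r}\ge\sigma\,(\E|G|^r)^{1/r},
\]
where $G$ is a standard Gaussian variable. On the other hand, Gaussian concentration (see~\cite[Chapter 3]{LT}) gives $\mathbb P(X>\E X+t)\le e^{-t^2/(2\sigma^2)}$. Hence
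\[
(\E X^r)^{1/r}\le\E X+\sigma\big(r\,2^{r/2-1}\Gamma(r/2)\big)^{1/r}.
\]
By Stirling's formula, both bounds are asymptotic to $\sigma\sqrt{r/e}$ as $r\to\infty$.
\end{proof}

For functions $w_0,w_1$ on $\R^n$ as above, we apply these notions also to $w_0\otimes w_1$ on $\R^{2n}$. The Gaussian $\gamma$ factorizes, so that
\begin{equation}\label{Zprod}
Z_\Gamma(w_0\otimes w_1)=Z_\Gamma(w_0)\,Z_\Gamma(w_1).
\end{equation}
The operator norm factorizes too:
\begin{equation}\label{sprod}
\sigma_\delta(w_0\otimes w_1)=\sigma_\delta(w_0)\,\sigma_\delta(w_1).
\end{equation}
Indeed, one inequality follows by testing with product functions. The other is the standard use of Minkowski's integral inequality, as in~\cite{Be}. Let $T_{w_0}$ act in $x$ and $T_{w_1}$ act in $y$, and take the $L^q$-norms with weight $\gamma$. Since $q\ge2$,
\begin{align*}
\|T_{w_0}T_{w_1}F\|_{L^q_yL^q_x}&\le\sigma_\delta(w_0)\|T_{w_1}F\|_{L^q_yL^2_x}\\
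&\le\sigma_\delta(w_0)\|T_{w_1}F\|_{L^2_xL^q_y}\le\sigma_\delta(w_0)\sigma_\delta(w_1)\|F\|_2 .
\end{align*}

We also note that $S(m)$ can be computed on real-valued functions. If $u=u_1+iu_2$ with $u_1,u_2$ real, then $\|u\|_m^2=\|u_1\|_m^2+\|u_2\|_m^2$ because $m$ is even, while
\begin{equation}\label{real}
\|u\|_q^2=\|u_1^2+u_2^2\|_{q/2}\le\|u_1\|_q^2+\|u_2\|_q^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{BM}]
Fix $\delta>0$ and set $w:=e^{-\delta|\xi|^2}/m_\varrho$. Define $w_0$ and $w_1$ in the same way from $\varrho_0$ and $\varrho_1$. These functions are even, bounded and integrable. We claim that, for every $k$ and every $\Gamma\in\mathcal G_k$,
\begin{equation}\label{graph}
Z_\Gamma(w)^2\ge Z_\Gamma(w_0)\,Z_\Gamma(w_1).
\end{equation}

To see this, observe that for $b>0$ and $r\ge0$,
\begin{equation}\label{gauss}
e^{-br^2}=\int_\R\one_{\{r\le e^t\}}\,2b\exp(2t-be^{2t})\,dt,
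\end{equation}
and that the density in this integral is log-concave. In~\eqref{Z}, we insert the definition of $1/m_\varrho(\xi_e)$ for each edge. We also use~\eqref{gauss} for each factor $e^{-\delta|\xi_e|^2}$ and each factor $\hat\gamma(\partial_v\xi)$. By Tonelli's theorem,
\[
Z_\Gamma(w)=\int V(s)\,\Pi(s)\prod_e\varrho(\tau^e)\,ds .
\]
Here $s$ collects the variables $\tau^e\in\R^J$ and the variables $t$ coming from~\eqref{gauss}. The function $\Pi$ is a constant multiple of a product of the densities in~\eqref{gauss}, so it is log-concave. The function $V(s)$ is the volume of the set of vectors $\xi=(\xi_e)$ for which each of the seminorms
\[
N_j(\xi_e),\qquad|\xi_e|,\qquad|\partial_v\xi|
\]
is at most the exponential of the corresponding component of $s$. By Lemma~\ref{vol}, $V$ is log-concave.

The same formula, with the same $V$ and $\Pi$, holds for $w_0$ and $w_1$. By~\eqref{mid}, the three integrands satisfy the hypothesis of the Pr\'ekopa--Leindler inequality with parameter $1/2$. This proves~\eqref{graph}.

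Summing~\eqref{graph} over $\Gamma$ and using~\eqref{Zprod}, we find
\[
\sum_{\Gamma\in\mathcal G_k}Z_\Gamma(w\otimes w)\ge\sum_{\Gamma\in\mathcal G_k}Z_\Gamma(w_0\otimes w_1).
\]
Lemma~\ref{wick} in dimension $2n$ and~\eqref{sprod} then give
\begin{equation}\label{sdelta}
\sigma_\delta(w)^2\ge\sigma_\delta(w_0)\,\sigma_\delta(w_1).
\end{equation}

It remains to let $\delta\to0$. The operator $T:=m_\varrho^{-1/2}(D)$ has norm $S(m_\varrho)^{-1/2}$ from $L^2$ to $L^q$, and $T_w=T\,e^{-\delta|D|^2/2}$. Thus $\sigma_\delta(w)\le S(m_\varrho)^{-1/2}$. Moreover, $T_wf\to Tf$ in $L^q$ for each $f\in L^2$, and $\gamma\uparrow1$. It follows that $\sigma_\delta(w)\to S(m_\varrho)^{-1/2}$. The same holds for $w_0$ and $w_1$, so~\eqref{sdelta} yields the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{logconv}]
For $y\in[0,\infty)^J$, repeated integration gives
\[
\frac1{\omega+\sum_jy_j}=J!\int_{\{y_j'\ge y_j\ \forall j\}}\frac{dy'}{(\omega+\sum_jy_j')^{J+1}} .
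\]
Substituting $y_j'=e^{\alpha_j\tau_j}$, we see that the symbol~\eqref{symbol} equals $m_\varrho$ with
\begin{equation}\label{rho}
\varrho(\tau)=\frac{J!\,\prod_j\alpha_je^{\alpha_j\tau_j}}{\big(\omega+\sum_je^{\alpha_j\tau_j}\big)^{J+1}} .
\end{equation}
This function is jointly log-concave in $(\tau,\log\omega)$. Hence~\eqref{mid} holds for the densities corresponding to $\omega_0$, $\omega_1$ and $\sqrt{\omega_0\omega_1}$. Condition~\eqref{sub} does not depend on $\omega$, so Theorem~\ref{BM} shows that $\log S(m)$ is midpoint convex in $\log\omega$. It is also continuous, because $S(m)$ is concave in $\omega$.
\end{proof}

\section{Proof of Theorem~\ref{main1}}\label{sec2}

It is enough to work under (H2), thanks to the following observation.

\begin{lem}\label{split}
If {\rm(H1)} holds, then $m$ has a representation~\eqref{symbol} that satisfies {\rm(H2)}.
\end{lem}

\begin{proof}
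Suppose that $N_1$ is regular, and write $\alpha:=\alpha_1$. Choose positive definite matrices $A_1,\dots,A_I$ that span the space of symmetric matrices. For small $\varepsilon>0$, the function
\[
\tilde N(\xi):=\Big(N_1(\xi)^\alpha-\varepsilon\sum_{i=1}^I(A_i\xi\cdot\xi)^{\alpha/2}\Big)^{1/\alpha}
\]
is even, homogeneous of degree one, and $C^2$-close to $N_1$ near the unit sphere. It is therefore a regular norm. We replace $N_1^\alpha$ by the sum of $\tilde N^\alpha$ and the $\alpha$-th powers of the norms $\varepsilon^{1/\alpha}(A_i\xi\cdot\xi)^{1/2}$. The values of these last norms determine $\xi\otimes\xi$, and hence $\xi$ up to sign.
\end{proof}

From now on we assume (H2). On the hyperplane $\xi_1+\dots+\xi_q=0$ of $(\R^n)^q$ we use the measure $d\Sigma:=d\xi_1\cdots d\xi_{q-1}$, which is invariant under permutations. For $u_1,\dots,u_q\in H_m$,
\begin{equation}\label{multi}
\int_{\R^n}u_1\cdots u_q\,dx=\int\hat u_1(\xi_1)\cdots\hat u_q(\xi_q)\,d\Sigma .
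\end{equation}
The right-hand side converges absolutely, by~\eqref{HY} and Young's inequality.

We will use the classical description of the measurable solutions of Cauchy's functional equations. If a unimodular measurable function $\chi$ satisfies $\prod_i\chi(\xi_i)=1$ for $\Sigma$-almost every point, then $\chi(\xi)\chi(\eta)$ is almost everywhere a function of $\xi+\eta$. So $\chi$ is almost everywhere a constant multiple of a character. Likewise, a real measurable function $\theta$ with $\sum_i\theta(\xi_i)=0$ for $\Sigma$-almost every point is almost everywhere affine.

The next lemma reduces the problem to the modulus of the Fourier transform. This reduction follows the ideas of~\cite{LS,BLS}.

\begin{lem}\label{phase}
There is a real and even ground state $Q$ with $\hat Q\ge0$. If $u$ is any real optimizer, then $|\hat u|>0$ almost everywhere, and $u=\pm v(\cdot-a)$ for some $a\in\R^n$, where $\hat v=|\hat u|$.
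\end{lem}

\begin{proof}
Let $u$ be real, and define $v$ by $\hat v=|\hat u|$. Then $v$ is real and even, $\|v\|_m=\|u\|_m$, and $\|v\|_q\ge\|u\|_q$ by~\eqref{multi}. So there is a minimizing sequence of real even functions $u_k$ with $\hat u_k\ge0$ and $\|u_k\|_m=1$. We may assume that it converges weakly in $H_m$ to some $u$.

Split $u_k=u_k'+u_k''$, where $\hat u_k'=\hat u_k\one_{B_r}$. By the argument for~\eqref{HY}, $\|u_k''\|_q$ is small for large $r$, uniformly in $k$. For fixed $r$, the functions $u_k'$ converge locally uniformly. Hence $u_k\to u$ in $L^q_{\rm loc}$. Moreover,
\[
\|u_k'\|_q^q\le\|u_k'\|_\infty^{q-2}\|u_k\|_2^2\le\frac1\omega\Big(\int_{B_r}\hat u_k\Big)^{q-2},
\]
which shows that $u\ne0$. Put $t:=\|u\|_m^2\in(0,1]$. Along a subsequence, the Brezis--Lieb lemma~\cite{BL} gives
\[
S(m)^{-q/2}=\|u\|_q^q+\lim_k\|u_k-u\|_q^q\le S(m)^{-q/2}\big(t^{q/2}+(1-t)^{q/2}\big).
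\]
Thus $t=1$ and $u$ is an optimizer. A positive multiple of $u$ is the required $Q$.

Now let $u$ be any real optimizer, normalized to be a ground state. Then $v$ is a ground state too. So $f:=|\hat u|$ solves
\begin{equation}\label{Feq}
mf=f*\cdots*f\qquad(q-1\mbox{ factors}).
\end{equation}
The function $f*f$ is continuous and positive at the origin, since $f$ is even and belongs to $L^2$. As $q-2$ is even, the convolution of $q-2$ copies of $f$ is bounded below by $c\one_{B_\rho}$ for some $c,\rho>0$. Hence $mf\ge c\,f*\one_{B_\rho}$. It follows that $f>0$ almost everywhere in the $\rho$-neighborhood of its support, and so $f>0$ almost everywhere in $\R^n$.

Write $\hat u=\chi f$, with $|\chi|=1$. Since $\|u\|_q=\|v\|_q$, formula~\eqref{multi} forces $\prod_i\chi(\xi_i)=1$ for $\Sigma$-almost every point. Therefore $\chi(\xi)=c\,e^{-2\pi ia\cdot\xi}$, and $c=\pm1$ because $u$ is real.
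\end{proof}

We now apply Theorem~\ref{BM} to small perturbations of the symbol. Let $\varrho$ be as in~\eqref{rho}. Given a real function $\zeta\in C_c^\infty(\R^J)$, we set
\[
m_\varepsilon:=m_{\varrho e^{\varepsilon\zeta}}\qquad\mbox{and}\qquad h_\zeta(\xi):=m(\xi)\int_{\R^J}\zeta(\tau)\varrho(\tau)\one_{K_\tau}(\xi)\,d\tau .
\]
Then $|h_\zeta|\le\|\zeta\|_\infty$ and, uniformly in $\xi$,
\begin{equation}\label{expand}
m_\varepsilon=m\,\big(1-\varepsilon h_\zeta+O(\varepsilon^2)\big).
\end{equation}

\begin{lem}\label{semi}
For each $\zeta$ there is $C>0$ such that, for all $\varepsilon\in\R$,
\[
\log S(m_\varepsilon)+\log S(m_{-\varepsilon})\ge2\log S(m)-C\varepsilon^2 .
\]
\end{lem}

\begin{proof}
By~\eqref{rho}, the function $g:=-\log\varrho$ has positive definite Hessian at every point. For $\tau,\tau'\in\R^J$ and $v:=\tau'-\tau$, we have
\[
\Delta:=g(\tau)+g(\tau')-2g\Big(\frac{\tau+\tau'}2\Big)=\int_0^1\min\{s,1-s\}\,D^2g(\tau+sv)[v,v]\,ds\ge0 .
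\]
Put $d:=\min\{|v|,1\}$, and suppose that $\tau$ lies in the support of $\zeta$. We restrict the integral to $s\le\min\{1/2,1/|v|\}$, so that $\tau+sv$ stays in a fixed compact set. This gives $\Delta\ge cd^2$, with $c>0$ depending only on $\zeta$ and $\varrho$. By symmetry, the same bound holds if $\tau'$ lies in the support of $\zeta$.

Since $|\zeta(\tau)-\zeta(\tau')|\le C_1d$, in all cases we obtain
\[
\varepsilon\big(\zeta(\tau)-\zeta(\tau')\big)\le\Delta+C\varepsilon^2,\qquad\mbox{with }C:=\frac{C_1^2}{4c}.
\]
This is condition~\eqref{mid} for $\varrho_0:=\varrho e^{\varepsilon\zeta}$ and $\varrho_1:=\varrho e^{-\varepsilon\zeta-C\varepsilon^2}$. The corresponding symbols are $m_\varepsilon$ and $e^{C\varepsilon^2}m_{-\varepsilon}$, and they are comparable to $m$. The claim follows from Theorem~\ref{BM}.
\end{proof}

Condition (H2) ensures that there are enough such perturbations.

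\begin{lem}\label{sep}
Let $F\in L^1(\R^n)$ be real and even. If $\int h_\zeta F\,d\xi=0$ for all $\zeta\in C_c^\infty(\R^J)$, then $F=0$.
\end{lem}

\begin{proof}
The sets $K_\tau$ are compact, and Fubini's theorem gives
\[
\int_{\R^J}\zeta(\tau)\varrho(\tau)\Big(\int_{K_\tau}mF\,d\xi\Big)d\tau=0 .
\]
The inner integral is continuous in $\tau$, so it vanishes for every $\tau$.

The map $N:=(N_1,\dots,N_J)$ is proper, so the image of the measure $mF\,d\xi$ under $N$ is locally finite. We have just shown that this image vanishes on all boxes $\prod_j[0,e^{\tau_j}]$. It therefore vanishes on all bounded Borel sets.

If $A\subset\R^n$ is compact and $A=-A$, then $A=N^{-1}(N(A))$ by (H2). Thus $\int_AmF=0$ for every such $A$. Since $mF$ is even, $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $Q$ be given by Lemma~\ref{phase}, and set $f:=\hat Q$, which is positive almost everywhere.
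\smallskip

\emph{Uniqueness.} Let $u$ be a real ground state, and let $A:=\|Q\|_m^2=\|u\|_m^2$, recall~\eqref{norm}. We test $S(m_\varepsilon)$ with $Q$ and $S(m_{-\varepsilon})$ with $u$. By~\eqref{expand} and Lemma~\ref{semi},
\[
-C\varepsilon^2\le\frac\varepsilon A\int_{\R^n} h_\zeta\,m\,\big(|\hat u|^2-f^2\big)\,d\xi+O(\varepsilon^2).
\]
Since $\varepsilon$ can have either sign, the integral vanishes for every $\zeta$. Lemma~\ref{sep} gives $|\hat u|=f$, and Lemma~\ref{phase} gives $u=\pm Q(\cdot-a)$.

Now let $u=u_1+iu_2$ be a complex ground state. By~\eqref{real}, each of $u_1$ and $u_2$ is either zero or an optimizer. So $u_l=c_lQ(\cdot-a_l)$, with $c_l\in\R$. If both are nonzero, equality in~\eqref{real} makes $u_1^2$ and $u_2^2$ proportional. Comparing their integrals, we find $Q^2(\cdot-a_1)=Q^2(\cdot-a_2)$. As $Q^2$ is integrable and nonzero, $a_1=a_2$. Hence $u=cQ(\cdot-a)$, and $|c|=1$ by~\eqref{norm}.
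\smallskip

\emph{The even part of $\ker L_+$.} Since $Q$ is even, the even and odd parts of an element of $\ker L_+$ belong to $\ker L_+$. Let $z\in\ker L_+$ be even, so that $\hat z$ is real and even.

We test the equation for $z$ with $Q$, and the equation for $Q$ with $z$. Comparing the two results, we get
\[
\int m f\hat z\,d\xi=\int Q^{q-1}z\,dx=0 .
\]
Also, $\|z\|_m^2=(q-1)\int Q^{q-2}z^2$. Consequently, for small $t$,
\[
\|Q+tz\|_m^2=A+t^2\|z\|_m^2,\qquad\|Q+tz\|_q^q=A+\frac q2t^2\|z\|_m^2+O(|t|^3).
\]
Thus $\log R_m(Q+tz)=\log S(m)+O(|t|^3)$. Using~\eqref{expand}, we deduce that
\[
\log R_{m_\varepsilon}(Q+tz)=\log S(m)-\varepsilon b_0-\varepsilon t\,b_1+O\big(\varepsilon^2+|\varepsilon|t^2+|t|^3\big),
\]
where
\[
b_0:=\frac1A\int h_\zeta\,mf^2\,d\xi\qquad\mbox{and}\qquad b_1:=\frac2A\int h_\zeta\,mf\hat z\,d\xi .
\]
We add the same formula with $(-\varepsilon,-t)$ in place of $(\varepsilon,t)$, and we apply Lemma~\ref{semi}. This gives
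\[
2\varepsilon t\,b_1\le C'\big(\varepsilon^2+|\varepsilon|t^2+|t|^3\big),
\]
with $C'$ independent of $\varepsilon$ and $t$. Choosing $t=\lambda\varepsilon$ and letting $\varepsilon\to0$, we get $2\lambda b_1\le C'$ for every $\lambda\in\R$. Hence $b_1=0$ for every $\zeta$. By Lemma~\ref{sep}, $mf\hat z=0$, that is, $z=0$.
\smallskip

\emph{The odd part of $\ker L_+$.} Let $z\in H_m$ be real and odd, and write $\hat z=i\theta f$, with $\theta$ real and odd. Let $d\Pi:=f(\xi_1)\cdots f(\xi_q)\,d\Sigma$. By~\eqref{Feq} and~\eqref{multi},
\[
\|z\|_m^2=\int\theta(\xi_1)^2\,d\Pi\qquad\mbox{and}\qquad\int Q^{q-2}z^2\,dx=-\int\theta(\xi_1)\theta(\xi_2)\,d\Pi .
\]
Since $\Pi$ is invariant under permutations,
\[
\langle L_+z,z\rangle=\frac1q\int\Big(\sum_{i=1}^q\theta(\xi_i)\Big)^2d\Pi .
\]
If $L_+z=0$, then $\theta$ is affine. Being odd, it is linear, and so $z$ is a linear combination of the $\partial_iQ$.

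Conversely, we check that $\partial_iQ\in\ker L_+$. Let $Q_t:=Q(\cdot+te_i)$ and $z_t:=(Q_t-Q)/t$. Then $m(D)z_t=V_tz_t$, where
\[
0\le V_t\le(q-1)\big(Q^{q-2}+Q_t^{q-2}\big)
\]
and $V_t\to(q-1)Q^{q-2}$ in $L^{q/(q-2)}$ as $t\to0$. We split $Q^{q-2}$ into a bounded function and a function that is small in $L^{q/(q-2)}$, and we do the same for its translate. Together with~\eqref{HY}, this gives $\|z_t\|_m^2\le C\|z_t\|_2^2$, uniformly in $t$.

Since $m(\xi)\to\infty$ as $|\xi|\to\infty$, for a fixed large $r$ we obtain
\[
\|z_t\|_m^2\le2C\int_{B_r}|\hat z_t|^2\,d\xi\le2C(2\pi r)^2\|Q\|_2^2 .
\]
Therefore $\partial_iQ\in H_m$, and $z_t\to\partial_iQ$ weakly in $H_m$. Passing to the limit in the equation, we find $L_+\partial_iQ=0$.
\smallskip

\emph{The kernel of $L_-$.} Clearly $L_-Q=0$. For a real $z\in H_m$, write $\hat z=\theta f$, so that $\theta(-\xi)=\overline{\theta(\xi)}$. As above,
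\[
\langle L_-z,z\rangle=\frac12\int\big|\theta(\xi_1)-\theta(-\xi_2)\big|^2\,d\Pi .
\]
The marginal of $\Pi$ in $(\xi_1,\xi_2)$ has a positive density. So $L_-z=0$ forces $\theta$ to be constant, and the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{main2}}\label{sec3}

For a nonzero $u\in H_m$, we write
\[
M(u):=\|u\|_2^2,\qquad A(u):=\|u\|_q^q,\qquad D_j(u):=\int_{\R^n}N_j^{\alpha_j}|\hat u|^2\,d\xi>0 .
\]
Suppose that, for some $\omega\in\R$,
\begin{equation}\label{poho}
\omega M(u)+\sum_jD_j(u)=A(u)\quad\mbox{and}\quad\sum_j\alpha_jD_j(u)=\frac{n(q-2)}q\,A(u).
\end{equation}
By the assumption on the exponents, the second identity gives $\sum_jD_j(u)<\frac2qA(u)$. The first one then implies
\begin{equation}\label{ratio}
\frac{\omega M(u)}{A(u)}>\frac{q-2}q .
\end{equation}

The ground state $Q_\omega$ satisfies~\eqref{poho}. The first identity is~\eqref{norm}, and the second follows by differentiating $R_m(Q_\omega(\lambda\,\cdot))$ at $\lambda=1$.

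Let $\varphi(s)$ be the value of $\log S(m)$ at $\omega=e^s$. By Corollary~\ref{logconv}, $\varphi$ is convex. At the point $s=\log\omega$, it is touched from above by the smooth function
\[
s\longmapsto\log\frac{e^sM(Q_\omega)+\sum_jD_j(Q_\omega)}{\|Q_\omega\|_q^2}.
\]
Therefore $\varphi$ is differentiable and, by~\eqref{ratio},
\[
\varphi'(\log\omega)=\frac{\omega M(Q_\omega)}{A(Q_\omega)}>\frac{q-2}q .
\]
Recalling~\eqref{norm}, we conclude that
\[
M(Q_{e^s})=\varphi'(s)\,\exp\Big(\frac q{q-2}\varphi(s)-s\Big).
\]
The first factor is positive and nondecreasing, and the second is strictly increasing. This proves that the mass is strictly increasing in $\omega$.

Finally, let $u$ minimize $\mathcal E$ among the functions of mass $\mu$. Then $u$ solves~\eqref{eq}, with a Lagrange multiplier $\omega\in\R$ in~\eqref{symbol}. Testing the equation with $u$ gives the first identity in~\eqref{poho}. Differentiating $\mathcal E(\lambda^{n/2}u(\lambda\,\cdot))$ at $\lambda=1$ gives the second. Hence $\omega>0$, by~\eqref{ratio}.

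We show that $u$ is a ground state for this frequency, by a known argument (see, for instance,~\cite{DST}). Set $\mathcal J:=\mathcal E+\frac\omega2M$. Given a nonzero $v\in H_m$, choose $t_0>0$ with $M(t_0v)=\mu$. Then
\[
\frac{q-2}{2q}R_m(v)^{\frac q{q-2}}=\max_{t>0}\mathcal J(tv)\ge\mathcal J(t_0v)\ge\mathcal J(u)=\frac{q-2}{2q}R_m(u)^{\frac q{q-2}} .
\]
So $u$ is a ground state, and Theorem~\ref{main1} shows that it coincides with $Q_\omega$ up to phase and translation. By the monotonicity of the mass, $\omega$ is determined by $\mu$. This completes the proof of Theorem~\ref{main2}.

\end{document}
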